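\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{them}[prop]{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
\newtheorem{numex}[prop]{Example}
\newtheorem{numrmk}[prop]{Remark}

\newcommand{\rr}{\mathbb R}
\newcommand{\qq}{\mathbb Q}
\newcommand{\calo}{\mathcal O}
\newcommand{\cala}{\mathcal A}
\newcommand{\calc}{\mathcal C}
\newcommand{\calf}{\mathcal F}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Rec}{Rec}
\DeclareMathOperator{\vol}{vol}

\begin{document}
\title{\bf Closing theorem and branched cycles of cone structures}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the closing theorem: every compactly supported holonomic measure on the space of jets of $n$-dimensional submanifolds is a limit of closed branched submanifolds, all of whose jets stay close to its support. Hence Stokes' formula is the only obstruction to solving an open differential relation, of any order, by a closed branched submanifold.

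We then turn to Sullivan's structure cycles. For an open cone structure with connected fibers which is recurrent in a suitable sense, we determine exactly which structure cycles are limits of closed branched submanifolds everywhere tangent to the cones. Applications are given to positive currents on K\"ahler manifolds, to multivalued immersions into tori, and to Gaussian images, where we strengthen theorems of Burago--Ivanov and De Rosa--Lei--Young by controlling every tangent plane.
\end{abstract}

\tableofcontents

\section{Introduction}

A cone structure prescribes a set of admissible oriented $n$-planes at each point of a manifold $X$. Sullivan \cite{S} attached to it its {\em structure cycles}, the closed currents which are superpositions of admissible planes. He showed that they are dual to the forms which are positive on these planes. Invariant measures of flows, the foliation cycles of \cite{RS} and closed strongly positive currents are all examples. A structure cycle is in general a diffuse object, and this leaves a basic geometric question.

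\begin{quote}
{\em Suppose that the set of admissible planes is open. Which structure cycles are limits of compact geometric cycles all of whose tangent planes are admissible?}
\end{quote}

For $n=1$ one follows a long orbit until it nearly returns, and closes it up. Approximation by closed curves plays an important role in \cite{S}, and also in Ma\~n\'e's theory of holonomic measures \cite{Ma,Ba}. For $n\geq 2$ this argument breaks down, since the whole boundary of a large piece of leaf has to be closed up at once.

The closest earlier results concern the question obtained by replacing ``all tangent planes'' by ``most tangent planes''. Burago and Ivanov \cite{BI} proved that the Gaussian images of polyhedral chains in $\rr^N$, with real coefficients and planar boundary, obey in the limit only the linear constraint given by Stokes' formula. De Rosa, Lei and Young \cite{DLY} gave an explicit construction and obtained Lipschitz multigraphs. They deduced a converse to the theorem of De Lellis, Focardi and Spadaro \cite{DFS} that polyconvex integrands are quasiconvex for multivalued maps. In these constructions the chain is closed up by pieces of small area, whose planes need not be close to the prescribed ones. To our knowledge, the general question with pointwise control has remained open for $n\geq 2$.

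One cannot expect honest closed submanifolds (see Remark \ref{rmk:sharp}). We use {\em closed branched submanifolds}. These are compact objects which are locally finite sums of smooth submanifolds with positive constant weights, in the spirit of \cite{W,CMS,McD}. Since every branch is smooth, conditions of any order make sense for them. Their diffuse counterparts are the {\em holonomic measures}, that is, the measures on the space of jets of submanifolds which satisfy Stokes' formula. We prove the following.

\begin{quote}
{\bf Closing theorem} Let $R$ be an open set of $r$-jets of oriented $n$-dimensional submanifolds of $X$. Every compactly supported holonomic measure lying over $R$ can be approximated by closed branched submanifolds, with rational weights, all of whose $r$-jets belong to $R$.
\end{quote}

As a consequence, either $R$ has a closed branched solution, or on each compact set of jets over $R$ some total divergence is strictly positive. No invariance, ampleness or convexity is required of $R$.

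The proof is by duality. We consider finite sums of pieces of solutions with smooth weights, modulo signed cycles. If a given piece cannot be completed to a positive cycle, there is a positive functional which vanishes on all signed cycles. Such a functional is insensitive to compactly supported modifications of a solution. Together with positivity, this forces it, after averaging, to be the integral of a smooth null Lagrangian, and a sheaf argument shows that this Lagrangian is a global divergence. A holonomic measure then makes it vanish near the support of the measure. To reach a contradiction, we need to know that a neighborhood of the support, of a fixed size, is controlled by arbitrarily small pieces. This is proved by induction on scales. The method gives no bound on the number of branches.

In the last part of the paper we return to cone structures, that is, to $r=1$, where only a current on $X$ is given. Let $X$ be closed, and let $\calo$ be an open set of planes with nonempty connected fibers. Call a structure cycle {\em liftable} if its homology class comes from $H_n(\calo;\rr)$. We prove that, as soon as one liftable structure cycle is spread over all of $X$, the limits of closed branched submanifolds tangent to $\calo$ are, among structure cycles, exactly the liftable ones (Theorem \ref{thm:cone}). We give three applications of these ideas.
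\begin{itemize}
\item On a compact K\"ahler manifold, every closed strongly positive current is a limit of closed branched submanifolds whose tangent planes are uniformly close to complex ones. For effective analytic cycles the corresponding statement is false, by Babaee and Huh \cite{BH}.
\item A closed oriented $n$-manifold has an orientation preserving multivalued immersion into $T^n$ if and only if its real Euler and Pontryagin classes vanish.
\item The fillings of \cite{BI,DLY} can be chosen with all tangent planes in any connected open set which contains the prescribed planes and the boundary plane.
\end{itemize}

We end with our conventions. The manifold $X$ is Riemannian, of dimension $n+m$ with $n,m\geq 1$. A {\em sheet} is an oriented embedded $n$-dimensional submanifold without boundary, not necessarily closed. We write $J^r$, $1\leq r\leq\infty$, for the space of $r$-jets of sheets, and $p:J^r\to X$ for the projection. Thus $J^1$ is the bundle of oriented $n$-planes, which we identify with unit simple $n$-vectors. A sheet $\Sigma$ is {\em directed by} $U\subset J^r$ if its prolongation $j^r\Sigma:\Sigma\to J^r$ has values in $U$. An $n$-form $\beta$ on $J^k$ defines a function $\widehat\beta$ on $J^{k+1}$ by $(j^k\Sigma)^*\beta=\widehat\beta\,\vol_\Sigma$. Likewise an $n$-form $a$ on $X$ defines a function $\widehat a$ on $J^1$.

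In a chart $(x,y)\in\rr^n\times\rr^m$ we identify a function $u$ with its graph, oriented by $dx=dx^1\wedge\dots\wedge dx^n$, and we use the jet coordinates $(x,u_0,u_1,\dots)$, where $u_k=D^ku$. A {\em box} is a subset of $J^r$ given in some chart by $|x|<\delta$ and $|u_k|<\delta$ for $0\leq k\leq r$. Every jet is the center of a box. Unless otherwise stated, $r$ is finite and fixed, and measures are nonnegative.

\section{Branched submanifolds}

\subsection{Forms on sheets}

In this section we describe closed branched submanifolds as the positive cycles of a complex. This complex consists of the compactly supported forms, in the sense of \cite{CM}, on the non-Hausdorff manifold of germs of sheets.

\begin{defn}
A {\em closed branched submanifold} is a nonzero function $w$ on the set of germs of sheets, which vanishes on the germs based outside some compact subset of $X$, and has the following local form. Each point of $X$ has a neighborhood $W$, with finitely many sheets $\Sigma_j$ closed in $W$ and numbers $w_j>0$, such that
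\[
w(\sigma)=\sum_{j\,:\ \sigma\text{ is a germ of }\Sigma_j}w_j
\]
for every germ $\sigma$ based in $W$. It is {\em directed by} $U$ if all the $\Sigma_j$ are.
\end{defn}

Consider a finite formal sum $a=\sum_i(\Sigma_i,\omega_i)$, where $\omega_i$ is a compactly supported $k$-form on the sheet $\Sigma_i$. For a germ $\sigma$ based at $x$, let $a_\sigma$ be the sum of the germs at $x$ of those $\omega_i$ for which $\Sigma_i$ has germ $\sigma$ at $x$. We identify two sums if all their $a_\sigma$ agree. The {\em support} of $a$ is the closure in $J^r$ of the set of jets of the germs $\sigma$ with $a_\sigma\neq0$. It is compact.

\begin{defn}
For $U\subset J^r$ open, $\Omega^k(U)$ is the space of such sums with support in $U$, and $d(\Sigma,\omega)=(\Sigma,d\omega)$. An element $c$ of $C(U)=\Omega^0(U)$ is a {\em chain}. It is a {\em cycle} if $dc=0$. We write $c\geq0$ if $c=\sum(\Sigma_i,\rho_i)$ with all $\rho_i\geq0$.
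\end{defn}

Smooth functions on $J^r$ act on $\Omega^k(U)$ by multiplication. Using a cutoff function, we see that an element of $\Omega^k(U)$ can be written with sheets directed by $U$, and with nonnegative weights if it is a nonnegative chain.

Given $a$ and $x\in X$, we may discard the terms with $x\notin\supp\omega_i$ and group the others according to their germs at $x$. Thus, on a neighborhood $W$ of $x$,
\begin{equation}\label{eq:local}
a=\sum_j(\Sigma_j,\omega_j),\qquad\text{with the $\Sigma_j$ closed in $W$ and distinct as germs at $x$.}
\end{equation}
If $a$ is zero (resp.\ closed), so is each $\omega_j$ after shrinking $W$. By a partition of unity, operations defined sheet by sheet are therefore well defined. In particular we may set
\[
\langle c,g\rangle=\sum_i\int_{\Sigma_i}\rho_i\,(g\circ j^r\Sigma_i)\vol_{\Sigma_i}
\]
for a chain $c=\sum(\Sigma_i,\rho_i)\in C(U)$ and a continuous function $g$ on $U$. Stokes' formula gives $\langle z,\widehat{d\eta}\rangle=0$ for every cycle $z$ and every $(n-1)$-form $\eta$ on a finite order jet space. We say that $g$ {\em vanishes on cycles} if $\langle z,g\rangle=0$ for all cycles $z\in C(U)$.

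\begin{prop}\label{prop:rational}
Closed branched submanifolds directed by $U$ are the same as nonzero cycles $z\geq0$ in $C(U)$. Their weights can be made rational by multiplying them by factors arbitrarily close to $1$.
\end{prop}

\begin{proof}
For a cycle $z\geq 0$, the functions $\omega_j$ in Eq.~(\ref{eq:local}) are nonnegative constants near $x$. Conversely, a partition of unity turns the local sums $\sum w_j\Sigma_j$ into a cycle $z\geq0$ with $z_\sigma=w(\sigma)$. Only finitely many $w_j$ are involved. Choose a $\qq$-linear map $\ell:\rr\to\qq$ with $\ell(1)=1$ and all $\ell(w_j)/w_j$ close to $1$, and replace $w$ by $\ell\circ w$.
\end{proof}

\begin{defn}
A compactly supported measure $\nu$ on an open set $R\subset J^r$ is {\em approximable in $R$} if the following holds. For any continuous functions $g_1,\dots,g_l$ on $R$ and any $\eps>0$, there is a cycle $z\geq0$ in $C(R)$ with $|\langle z,g_i\rangle-\int g_i\,d\nu|<\eps$ for all $i$.
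\end{defn}

By Proposition \ref{prop:rational}, one may then take $z$ with rational weights.

\subsection{Bounded chains}

Fix an open set $R\subset J^r$. Let $u,v$ be two graphs over the same open subset of $\rr^n$, with $u-v$ compactly supported. If $\chi$ has compact support and equals $1$ near $\supp(u-v)$, then
\begin{equation}\label{eq:elem}
(v,\chi)-(u,\chi)
\end{equation}
is a cycle. Indeed, the two graphs coincide near $\supp d\chi$.

\begin{defn}
Let $e\geq0$ be a chain in $C(R)$. A chain $c\in C(R)$ is {\em bounded by $e$} if each of $c$ and $-c$ is $\leq te+z$, for some $t\geq0$ and some cycle $z\in C(R)$. The germ of a sheet $\Sigma$ at $x$ is bounded by $e$ if some chain $(\Sigma,\rho)$ with $\rho\geq0$ and $\rho(x)>0$ is. We denote by $D(e)\subset R$ the set of $r$-jets of the germs bounded by $e$.
\end{defn}

The chains bounded by $e$ form a vector space, which contains all cycles.

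\begin{lem}\label{lem:D}
\begin{itemize}
\item[i)] The set $D(e)$ is open, and every chain in $C(D(e))$ is bounded by $e$.
\item[ii)] If $u$ is directed by $D(e)$, $v$ is directed by $R$, and $u-v$ has compact support, then $v$ is directed by $D(e)$.
\item[iii)] If $r=1$, then $D(e)$ meets each fiber of $R\to X$ in a union of connected components.
\end{itemize}
\end{lem}

\begin{proof}
i) Suppose that the germ of $u$ at $x_0$ is bounded. Then all chains on $u$ supported in some ball around $x_0$ are bounded. Let $\theta$ be supported in this ball and equal to $1$ near $x_0$. Let $w$ be any germ, at a point $x_1$, whose $r$-jet is close to $j^ru(x_0)$. There is a small polynomial $q$ of degree $\leq r$ such that $v=u+\theta q$ has the same $r$-jet as $w$ at $x_1$, and $v$ is directed by $R$. Let $\theta_0$ be a compactly supported function equal to $1$ near $0$. By Taylor's formula,
\[
v+\theta_0\big((\cdot-x_1)/s\big)(w-v)
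\]
tends to $v$ in the $C^r$ topology as $s\to0$. For small $s$ it is thus a compactly supported modification of $u$, directed by $R$, with germ $w$ at $x_1$. By Eq.~(\ref{eq:elem}), the germ $w$ is bounded.

This shows that $D(e)$ is open, and that every germ with jet in $D(e)$ is bounded. If $\Sigma$ is directed by $D(e)$ and $\rho$ has compact support, then $|\rho|$ is at most a finite sum of nonnegative weights on $\Sigma$ defining bounded chains. Hence $(\Sigma,\rho)$ is bounded.

ii) follows from i) and Eq.~(\ref{eq:elem}).

iii) Take a chart in which a given plane of $R$ is the jet $(0,0,0)$. If $P,P'$ are small matrices, the function $Px+\theta_0(x/s)(P'-P)x$ has small slope, uniformly in $s$. By ii), applied with $s$ small, $(0,0,P)\in D(e)$ implies $(0,0,P')\in D(e)$. So membership in $D(e)$ is locally constant along the fibers of $R$.
\end{proof}

Let $\Rec(R)$ be the union of the supports of all closed branched submanifolds directed by $R$.

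\begin{cor}\label{cor:rec}
The set $\Rec(R)$ is open. Every chain in $C(\Rec(R))$ is $\leq z$ for some cycle $z\geq0$ in $C(\Rec(R))$. If $e\leq z$ for some cycle $z\in C(R)$, then $D(e)\subset\Rec(R)$.
\end{cor}

\begin{proof}
If $e\leq z$, then a nonnegative chain bounded by $e$ lies below a cycle, which is necessarily nonnegative. This proves the last claim. It follows that $\Rec(R)$ is the union of the open sets $D(z)$, for $z\geq0$ a cycle. This union is directed, because cycles can be added. Any chain lies below a nonnegative chain on the same sheets, so we conclude by Lemma \ref{lem:D} i).
\end{proof}

\section{From positive functionals to null Lagrangians}

\subsection{Lagrangians vanishing on cycles}

Our first goal is to show that there are enough signed cycles to detect global divergences.

\begin{lem}\label{lem:poincare}
Let $B$ be a box and $B'$ the concentric box of half its size. Let $a\in\Omega^k(B')$ be closed, with $1\leq k\leq n$. If $k=n$, assume also that its total integral is zero. Then $a\in d\Omega^{k-1}(B)$.
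\end{lem}

\begin{proof}
Sheets directed by $B'$ are locally graphs. For $\theta\in C^\infty(\rr^n)$, let $[\theta]$ denote the operation $(u,\omega)\mapsto(\theta u,\omega)$. By Eq.~(\ref{eq:local}), the projection of $\supp a$ to $\rr^n$ is covered by balls $W_1,\dots,W_l$, over each of which $a$ is a finite sum $\sum_\alpha(u_\alpha,d\eta_\alpha)$ with the $u_\alpha$ directed by $B'$. Take a partition of unity $\phi_0,\dots,\phi_l$ on $\rr^n$, where $\phi_0$ vanishes near this projection and $\phi_i$ has compact support in $W_i$ for $i\geq1$.

Repeat the list $\phi_0/q,\dots,\phi_l/q$ exactly $q$ times, and let $\theta_0=0,\theta_1,\theta_2,\dots$ be its partial sums, the last of which is $1$. Their derivatives of orders $1,\dots,r$ are $O(1/q)$. So for large $q$, all the $\theta_su_\alpha$ are directed by $B$. Now
\[
a-[0]a=\sum_s\big([\theta_s]a-[\theta_{s-1}]a\big).
\]
A term with $\theta_s-\theta_{s-1}=\phi_0/q$ is zero. A term with $\theta_s-\theta_{s-1}=\phi_i/q$, $i\geq1$, is the differential of
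\[
\sum_\alpha\big((\theta_su_\alpha,\chi\eta_\alpha)-(\theta_{s-1}u_\alpha,\chi\eta_\alpha)\big),
\]
where $\chi$ has compact support in $W_i$ and equals $1$ near $\supp\phi_i$. Finally, $[0]a$ is a closed compactly supported form on a ball, with zero integral if $k=n$. It has a compactly supported primitive there.
\end{proof}

\begin{defn}
A {\em holonomic measure} is a nonzero finite measure $\mu$ with compact support on $J^\infty$, such that $\int\widehat{d\eta}\,d\mu=0$ for every finite $k$ and every $(n-1)$-form $\eta$ on $J^k$. It {\em lies over} $U\subset J^r$ if its support projects into $U$.
\end{defn}

\begin{prop}\label{prop:exact}
Let $f$ be a smooth function on an open set $U\subset J^r$ which vanishes on cycles.
\begin{itemize}
\item[i)] We have $\int f\,d\mu=0$ for every holonomic measure $\mu$ lying over $U$.
\item[ii)] If $r=1$, then locally on $U$ we have $f=\widehat a$ for a unique germ $a$ of closed $n$-form on $X$. The forms $p^*a$ glue to an exact form on $U$.
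\end{itemize}
\end{prop}

\begin{proof}
For $V\subset U$ open, let $\calc^j(V)$ be the algebraic dual of $\Omega^{n-j}(V)$. Partitions of unity show that $\calc^j$ is a fine sheaf on $U$. The transpose of $d$, with the usual signs, gives a complex
\[
0\to\rr\to\calc^0\to\dots\to\calc^{n-1}\to\calc^n ,
\]
in which $1\in\rr$ is sent to the total integral. By Lemma \ref{lem:poincare}, this complex is exact on stalks up to and including $\calc^{n-1}$. The functional $\langle\cdot,f\rangle\in\calc^n(U)$ vanishes on $\ker d$. It is therefore the differential of a global section of $\calc^{n-1}$.

Suppose that $0\to\rr\to\calf^0\to\dots\to\calf^n$ is another complex of fine sheaves, exact in the same range, with a morphism to $\calc^\bullet$ which is the identity on $\rr$. In both complexes, the quotient of the locally exact sections of degree $n$ by the globally exact ones is $H^n(U;\rr)$, and the morphism induces the identity of this group. Consequently, {\em a locally exact section of $\calf^n$ which maps to $\langle\cdot,f\rangle$ is globally exact.}

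i) Let $\calf^j$ be the sheaf on $U$ of horizontal $j$-forms of locally finite order. These are the $j$-forms on the higher jet spaces over $U$, modulo those which vanish on all prolonged sheets. They map to $\calc^j$ by integration along sheets. The algebraic Poincar\'e lemma (\cite{T}, \cite[\S5.4]{O}) states that over a box this complex is exact in degrees $<n$, and that a horizontal $n$-form is exact there if its Euler--Lagrange expression vanishes. By Eq.~(\ref{eq:elem}), the Euler--Lagrange expression of $f\vol$ vanishes. Hence $f\vol=d\eta$ with $\eta\in\calf^{n-1}(U)$. Multiply $\eta$ by a compactly supported function on $U$ equal to $1$ near the projection of $\supp\mu$. The result is represented by a global form on some $J^k$, and i) follows.

ii) Write $f\vol=F(x,y,P)\,dx$ on a box. The second order terms of the Euler--Lagrange expression vanish, so $F$ is affine in $P$ along rank one directions. In particular $F$ is affine in each entry of $P$, hence is a polynomial in $P$. A rank one affine function is an affine combination of minors \cite[Chapter 5]{D}. Thus $f=\widehat a$ for a smooth $n$-form $a$ on an open subset of $X$. This form is unique, since the planes of a nonempty open subset of a Grassmannian span the exterior power. The Euler--Lagrange equations now say that $da(\partial_{y^i}\wedge\xi)=0$ for all $i$ and for an open set of planes $\xi$. So $da=0$. We conclude by taking for $\calf^\bullet$ the de Rham complex of $U$.
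\end{proof}

\subsection{Regularization}

We now show that a one-sided bound is enough to turn an abstract functional into a Lagrangian.

Let $B$ be a box. Let $V$ be a linear functional on $C(B)$ which is {\em positive} (nonnegative on nonnegative chains) and zero on cycles. Each graph $u$ directed by $B$ then carries a Radon measure $V_u$, defined by $\int\rho\,dV_u=V(u,\rho)$. Suppose that $\theta$ has compact support, and that $u$, $v$ and $u+\theta(v-u)$ are directed by $B$. Applying Eq.~(\ref{eq:elem}) to $u$ and $u+\theta(v-u)$, and letting $\chi$ decrease to the indicator function of $\supp\theta$, we get
\begin{equation}\label{eq:compare}
V_v\big(\operatorname{int}\{\theta=1\}\big)\leq V_u(\supp\theta).
\end{equation}

\begin{lem}\label{lem:cont}
If $u_i\to u$ locally in the $C^r$ topology, and these graphs are directed by $B$, then $V_{u_i}\to V_u$ vaguely.
\end{lem}

\begin{proof}
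For fixed $\theta$ and large $i$, Eq.~(\ref{eq:compare}) applies to the pair $(u,u_i)$ in both orders. Hence $\limsup V_{u_i}(K)\leq V_u(K)$ for $K$ compact, and $\liminf V_{u_i}(O)\geq V_u(O)$ for $O$ open.
\end{proof}

For $b\in\rr^n$ and $q$ an $\rr^m$-valued polynomial of degree $\leq r$, set
\[
h_{b,q}(x,y)=\big(x+b,\;y+q(x+b)\big).
\]
Let $B'$ be a smaller concentric box. Let $\kappa(b,q)$ be a smooth probability density, supported in a sufficiently small neighborhood of $0$. Define
\[
V'(c)=\int\kappa(b,q)\,V(h_{b,q}c)\,db\,dq,\qquad c\in C(B').
\]
The integrand is continuous by Lemma \ref{lem:cont}. The functional $V'$ is again positive and zero on cycles.

\begin{lem}\label{lem:smooth}
There is a smooth function $F$ on $B'$ such that $V'_u=F(j^ru)\,dx$ for every $u$ directed by $B'$.
\end{lem}

\begin{proof}
Identify a jet with a pair $(x,\pi)$, where $\pi$ is a polynomial of degree $\leq r$. The map $h_{b,q}$ sends the graph of $\pi$ to that of $\pi'=\pi(\cdot-b)+q$. Taking $\pi'$ as a new variable instead of $q$, we find that $V'_\pi=F(x,\pi)\,dx$, where
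\[
F(x,\pi)=\int d\pi'\int\kappa\big(x'-x,\ \pi'-\pi(\cdot-x'+x)\big)\,dV_{\pi'}(x').
\]
The integration takes place over a compact subset of $B$, and $F$ is smooth.

Now let $u$ be arbitrary, and let $\pi$ be its Taylor polynomial of degree $r$ at $x$. Fix $\lambda>1$. Use cutoff functions equal to $1$ on a ball around $x$ and supported in the ball $\lambda$ times larger. By Taylor's formula, the interpolations between $u$ and $\pi$ are directed by $B'$ when the radius is small. So Eq.~(\ref{eq:compare}) for $V'$ gives, for small $s$,
\[
V'_\pi\big(B(x,s/\lambda)\big)\leq V'_u\big(B(x,s)\big)\leq V'_\pi\big(B(x,\lambda s)\big).
\]
Let $s\to0$ and then $\lambda\to1$. We see that $V'_u$ has the finite Lebesgue density $F(j^ru(x))$ at every point $x$. The lemma follows.
\end{proof}

The passage from local to global follows de Rham's regularization of currents \cite{dR}.

\begin{prop}\label{prop:reg}
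Let $g$ be a continuous function on an open set $U\subset J^r$. Let $\Lambda$ be a linear functional on $C(U)$ which is zero on cycles and satisfies $\Lambda(c)\leq\langle c,g\rangle$ for $c\geq0$. Let $U'\Subset U$ be open, $e\in C(U')$ and $\eps>0$. Then there is a smooth function $f$ on $U'$, vanishing on cycles, such that
\[
f\leq g+\eps\qquad\text{and}\qquad|\langle e,f\rangle-\Lambda(e)|<\eps .
\]
If $g=0$, one can take $f\leq0$.
\end{prop}

\begin{proof}
On a box $B\Subset U$, the functional $c\mapsto A\int_cdx-\Lambda(c)$ is positive for a large constant $A$, and it is zero on cycles. So the two preceding lemmas apply to it.

Let $\Phi_w$ be a smooth family of diffeomorphisms of $X$ with $\Phi_0=\mathrm{id}$. By Lemma \ref{lem:cont}, $\Lambda(\Phi_wc)$ is continuous in $w$. Hence we may average $\Lambda$ against a smooth probability density concentrated near $w=0$. The average is defined on any prescribed relatively compact open subset of $U$, and is zero on cycles. It satisfies the upper bound with $g$ increased by an arbitrarily small constant, and with no increase if $g=0$. Its value on $e$ is arbitrarily close to $\Lambda(e)$. Moreover, if $\Lambda$ is given by a smooth Lagrangian near some compact set, then so is the average.

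Cover $\overline{U'}$ by finitely many boxes, each relatively compact in a concentric box which is itself relatively compact in $U$. For each of them in turn, average over diffeomorphisms of $X$ which extend the corresponding maps $h_{b,q}$. By Lemma \ref{lem:smooth}, the final functional is given by a smooth Lagrangian on every box of the cover. These Lagrangians agree on overlaps, and they define $f$.
\end{proof}

\subsection{Duality}

We use M.~Riesz's extension theorem in the following form. Let $E$ be a vector space preordered by a convex cone, and let $Z$ be a subspace such that every element of $E$ lies below an element of $Z$. Then every positive linear functional on $Z$ extends to a positive linear functional on $E$.

\begin{prop}\label{prop:alt}
Let $e\geq0$ be a chain in $C(R)$ with $D(e)\not\subset\Rec(R)$. Let $U'\Subset D(e)$ be an open set containing $\supp e$. Then there is a smooth function $f\geq0$ on $U'$ which vanishes on cycles and satisfies $\langle e,f\rangle>0$.
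\end{prop}

\begin{proof}
By Corollary \ref{cor:rec}, no cycle in $C(R)$ is $\geq e$. Let $E$ be the space of chains bounded by $e$, and let $Z$ be the span of $e$ and the cycles. The functional $te+z\mapsto t$ is well defined on $Z$. It is positive, since $te+z\geq0$ with $t<0$ would give $z/|t|\geq e$. Let $V$ be a positive extension to $E$. By Lemma \ref{lem:D}, $E$ contains $C(D(e))$. Apply Proposition \ref{prop:reg} to $\Lambda=-V$ and $g=0$, and change the sign of the resulting function.
\end{proof}

\begin{prop}\label{prop:dense}
Let $\nu$ be a finite measure with compact support in an open set $U'\Subset\Rec(R)$. Assume that $\int f\,d\nu=0$ for every smooth function $f$ on $U'$ vanishing on cycles. Then $\nu$ is approximable in $R$.
\end{prop}

\begin{proof}
Otherwise, separation from a convex cone in $\rr^l$ gives a continuous function $g$ on $R$ with $\int g\,d\nu<0$, and with $\langle z,g\rangle\geq0$ for all cycles $z\geq0$ in $C(R)$. By Corollary \ref{cor:rec}, the functional $\langle\cdot,g\rangle$ extends from the cycles of $C(\Rec(R))$ to a positive functional $V$ on $C(\Rec(R))$. Apply Proposition \ref{prop:reg} to $\Lambda=\langle\cdot,g\rangle-V$. We obtain
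\[
0=\int f\,d\nu\leq\int(g+\eps)\,d\nu ,
\]
which is absurd for small $\eps$.
\end{proof}

\section{Closing of holonomic measures}

In this section we prove the closing theorem, whose precise statement is the following.

\begin{them}\label{thm:closing}
Let $R\subset J^r$ be open, and let $\mu$ be a holonomic measure lying over $R$. Then the projection $\nu$ of $\mu$ to $J^r$ is supported in $\Rec(R)$, and is approximable in $R$.
\end{them}

Throughout, $S\subset R$ denotes the support of $\nu$, which is the projection of $\supp\mu$.

\subsection{Propagation of the support}

The set $S$ need not contain any sheet. However, it can be followed along straight lines.

\begin{lem}\label{lem:viable}
Let $S_0$ be a compact subset of $S$ contained in a chart of $J^r$. There are constants $L,T_0>0$ with the following property. Let $j\in S_0$ have base coordinate $x_0$ and Taylor polynomial $\pi$, and let $|x-x_0|\leq T_0$. Then $S$ contains a jet $(x,u_0,\dots,u_r)$ with
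\[
|u_k-D^k\pi(x)|\leq L\,|x-x_0|^{r+1-k},\qquad 0\leq k\leq r .
\]
\end{lem}

\begin{proof}
Let $L>0$ bound $|u_{r+1}|$ on the part of $\supp\mu$ lying over a compact neighborhood of $S_0$ in the chart. For $T_0$ and $\eps$ small, everything below takes place in this neighborhood. Translating $x$ and subtracting $\pi$ from $y$ does not change $u_{r+1}$. So we may assume that $x_0=0$ and $\pi=0$.

Let the target point be $Tv$, with $|v|=1$ and $T>0$. Write $x=tv+x'$ with $x'\perp v$. Let $D_v$ be the total derivative in the direction $v$, and let $\mu'$ be $\mu$ multiplied by the positive factor $dx/\vol$. Taking $\eta=\phi\,\iota_vdx$ in the definition of a holonomic measure, we get
\begin{equation}\label{eq:div}
\int D_v\phi\,d\mu'=0
\end{equation}
for every smooth function $\phi$ with compact support in the chart of $J^r$.

Let $0<\eps<T/2$ and put $a_k(t)=L(t+2\eps)^{r+1-k}$. For $t\geq-\eps$ we have $a_k'\geq a_{k+1}$ for $k\leq r$, and $a_{r+1}=L$. Let $\chi\geq 0$ be smooth, nonincreasing, and positive exactly on $(-\infty,0)$. Set
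\[
\psi=\chi\big(|x'|^2-\eps^2\big)\prod_{k=0}^r\chi\big(|u_k|^2-a_k(t)^2\big).
\]
At the points of $\supp\mu$ over $\supp\psi$ with $-\eps\leq t\leq T+\eps$, we have
\[
D_v\big(|u_k|^2-a_k^2\big)\leq2a_ka_{k+1}-2a_ka_k'\leq0 ,
\]
and therefore $D_v\psi\geq0$.

Let $\lambda(t)\geq0$ be smooth, supported in $[-\eps,T+\eps]$ and nondecreasing for $t\leq T-\eps$, with $\lambda'(0)>0$. Take $\phi=\lambda\psi$. Then $D_v\phi\geq\lambda'\psi$ on $\supp\mu$, and $\lambda'\psi>0$ near $j$. By Eq.~(\ref{eq:div}), the function $\lambda'\psi$ must be negative somewhere on $S$. Thus $S$ has a point with $|t-T|\leq\eps$, $|x'|\leq\eps$ and $|u_k|\leq a_k(t)$ for all $k$. We conclude by letting $\eps\to0$.
\end{proof}

\begin{prop}\label{prop:uniform}
There is an open neighborhood $N\subset R$ of $S$ such that, for every chain $e\geq0$ in $C(R)$,
\[
S\subset D(e)\quad\Longrightarrow\quad N\subset D(e).
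\]
\end{prop}

\begin{proof}
Write $S$ as a finite union of compact sets as in Lemma \ref{lem:viable}. Assign to each $j\in S$ one of these sets containing it, together with its chart. Let $x_j$ be the base coordinate of $j$, and $\pi_j$ its Taylor polynomial in this chart. Let $\Delta_j(s)$ be the graph of $\pi_j$ over $B(x_j,s)$.

Since there are finitely many charts, there are constants $c,s_1>0$ with the following property. Let $j'\in S$ be within distance $c$ of $j$, and let $x$ be its base coordinate in the chart of $j$. Then $\Delta_{j'}(s_1)$ contains the graph, in the chart of $j$, of a function $u$ on $B(x,cs_1)$ with uniformly bounded $C^{r+1}$ norm and with $j^ru(x)=j'$. Moreover, for $s\leq s_1$, the graph of $u$ over $B(x,cs)$ lies in $\Delta_{j'}(s)$.

Consider the assertion
\[
(H_s)\qquad \Delta_j(s)\text{ is directed by }D(e)\text{ for all }j\in S.
\]
It holds for some $s>0$, because $D(e)$ is open and contains $S$. We claim that there is $s_0>0$, independent of $e$, such that $(H_s)$ implies $(H_{2s})$ for $s\leq s_0$.

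Let $j\in S$ and $|x-x_j|<2s$. Take the jet $j'\in S$ over $x$ given by Lemma \ref{lem:viable}, and the corresponding function $u$. By Taylor's formula,
\[
|D^k(\pi_j-u)|=O(s^{r+1-k})\quad\text{on }B(x,cs),\qquad0\leq k\leq r,
\]
with uniform constants. Let $\theta$ be a fixed function with compact support in the open unit ball, equal to $1$ near $0$. Put
\[
v=u+\theta\big((\cdot-x)/(cs)\big)(\pi_j-u)\qquad\text{on }B(x,cs).
\]
All $r$-jets of $v$ are within $O(s)$ of $j$. So $v$ is directed by $R$ if $s\leq s_0$, where $s_0$ does not depend on $e$. By $(H_s)$, the graph of $u$ over $B(x,cs)$ is directed by $D(e)$. Lemma \ref{lem:D} ii) then gives $j^r\pi_j(x)=j^rv(x)\in D(e)$. This proves the claim.

It follows that $(H_{s_0})$ holds. Finally, modify $\pi_j$ by adding $\theta((\cdot-x_j)/s_0)\,q$, where $q$ is a small polynomial of degree $\leq r$. By Lemma \ref{lem:D} ii) again, $D(e)$ contains all jets within a fixed distance of $j$.
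\end{proof}

\subsection{Proof of the closing theorem and examples}

\begin{proof}[Proof of Theorem \ref{thm:closing}]
Let $N$ be as in Proposition \ref{prop:uniform}, and choose an open set $U'$ with $S\subset U'\Subset N$. There is an open neighborhood $N'\subset U'$ of $S$ such that each jet of $N'$ lies in $\Phi(S)$, for some diffeomorphism $\Phi$ of $X$ with $\Phi(S)\subset U'$. Indeed, one may take extensions of the maps $h_{b,q}$ with $(b,q)$ small.

A diffeomorphism $\Phi$ transports $\mu$, once it is multiplied by the Jacobian of $\Phi$ along $n$-planes, to a holonomic measure whose support projects onto $\Phi(S)$. By Proposition \ref{prop:exact} i), every smooth function $f\geq0$ on $U'$ which vanishes on cycles is therefore zero on $N'$.

By compactness, there is a chain $e\geq0$ in $C(N')$ with $S\subset D(e)$: take a finite sum of small bumps on sheets through jets of $S$. Then $U'\Subset N\subset D(e)$. If $D(e)$ were not contained in $\Rec(R)$, Proposition \ref{prop:alt} would give a function $f$ as above with $\langle e,f\rangle>0$. This is impossible, since $f=0$ on $N'$. Hence $U'\Subset\Rec(R)$. The theorem now follows from Propositions \ref{prop:exact} i) and \ref{prop:dense}.
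\end{proof}

Since $R$ can be any neighborhood of $S$, the supports of the approximating cycles can be made to converge to $S$ in the Hausdorff distance.

\begin{cor}\label{cor:alternative}
For every open set $R\subset J^r$, exactly one of the following holds:
\begin{itemize}
\item[i)] there is a closed branched submanifold with integer weights directed by $R$;
\item[ii)] for every compact set $K\subset J^\infty$ lying over $R$, there is an $(n-1)$-form $\eta$ on a finite order jet space with $\widehat{d\eta}>0$ on $K$.
\end{itemize}
\end{cor}

\begin{proof}
The two cases exclude each other by Stokes' formula. If ii) fails for $K$, the functions $\widehat{d\eta}$ form a subspace of $C^0(K)$ which misses the open cone of positive functions. The Hahn--Banach theorem gives a holonomic measure supported in $K$. Apply Theorem \ref{thm:closing} and Proposition \ref{prop:rational}, and clear denominators.
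\end{proof}

\begin{numex}
Consider a smooth oriented $n$-dimensional foliation of a closed manifold, with an invariant transverse measure. Combining this measure with the volume of the leaves, and passing to the jets of the leaves, one gets a holonomic measure. So for every $r$, the Ruelle--Sullivan current \cite{RS} is a limit of closed branched submanifolds whose $r$-jets are uniformly close to jets of leaves. No growth or amenability condition on the leaves is needed.
\end{numex}

\begin{numex}
Let $X$ be a closed hyperbolic manifold. The totally geodesic $n$-dimensional submanifolds foliate $J^1$, and the Haar measure gives an invariant transverse measure. Taking $r=2$, we find closed branched $n$-dimensional submanifolds of $X$ with arbitrarily small second fundamental form. For surfaces in hyperbolic three-manifolds, Kahn and Markovic \cite{KM} obtain a stronger conclusion, namely honest $\pi_1$-injective surfaces. We make no claim about fundamental groups.
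\end{numex}

\section{Cone structures}

From now on $r=1$. In this case we can dispense with higher jets and start from a current on $X$.

\subsection{Approximation of structure cycles}

\begin{lem}\label{lem:descent}
Let $U\subset J^1$ be an open set whose fibers are connected or empty, and let $K\subset U$ be compact. There are open sets $K\subset U''\subset U'\Subset U$ with the following property. Every smooth function on $U'$ which vanishes on cycles is equal on $U''$ to $\widehat a$, where $a$ is a closed $n$-form on $p(U'')$ and $p^*a$ is exact on $U''$.
\end{lem}

\begin{proof}
Choose any open set $U''$ with $K\subset U''\Subset U$. Two points of $\overline{U''}$ in the same fiber are joined by a path in that fiber of $U$, and nearby pairs are joined by nearby paths. By compactness, all these paths can be taken in one open set $U'\Subset U$. By uniqueness, the germs of forms given by Proposition \ref{prop:exact} ii) are constant along such paths. So they define a form on $p(U'')$.
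\end{proof}

Let $X$ be closed and let $\calo\subset J^1$ be open. A finite measure $\nu$ with compact support in $\calo$ defines a current $T_\nu(a)=\int\widehat a\,d\nu$ on $X$.

\begin{defn}
We call $\nu$ a {\em structure cycle} of $\calo$ if $T_\nu$ is closed. It is {\em liftable} if the class of $T_\nu$ lies in the image of $p_*:H_n(\calo;\rr)\to H_n(X;\rr)$.
\end{defn}

Every structure cycle is liftable if $\calo\to X$ has a continuous section.

\begin{them}\label{thm:cone}
Let $X$ be closed, and let $\calo\subset J^1$ be open with nonempty connected fibers. Assume that there is a liftable structure cycle $\nu_0$ with $p(\supp\nu_0)=X$. Then $\Rec(\calo)=\calo$, and a structure cycle is approximable in $\calo$ if and only if it is liftable.
\end{them}

\begin{proof}
By compactness and Lemma \ref{lem:D} i), there is a chain $e\geq0$ in $C(\calo)$ with $p(D(e))=X$. Then $D(e)=\calo$ by Lemma \ref{lem:D} iii).

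Let $\nu$ be a liftable structure cycle. Choose a compact set $K\subset\calo$ containing the supports of $e$, $\nu_0$ and $\nu$, as well as singular cycles which lift the classes of $T_{\nu_0}$ and $T_\nu$. Take $U''$ and $U'$ as in Lemma \ref{lem:descent}, so that $p(U'')=X$. A smooth function $f$ on $U'$ which vanishes on cycles equals $\widehat a$ on $U''$, where $a$ is a closed form on $X$ and $p^*a$ is exact on $U''$. Hence
\begin{equation}\label{eq:zero}
\int f\,d\nu_0=T_{\nu_0}(a)=0,\qquad\int f\,d\nu=T_\nu(a)=0 .
\end{equation}

Suppose moreover that $f\geq0$. Then $f=0$ on $\supp\nu_0$. So for every $x\in X$, the function $\widehat a$ has a local minimum equal to zero at some plane of $T_xX$. In a graph chart centered at this plane, $\widehat a$ is a positive multiple of an affine combination of minors. The latter is affine in each matrix entry. Since it is nonnegative near $0$ and zero at $0$, varying one entry at a time shows that it vanishes near $0$. Thus $a=0$, and $\langle e,f\rangle=0$.

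By Proposition \ref{prop:alt} we conclude that $\Rec(\calo)=\calo$. Then Eq.~(\ref{eq:zero}) and Proposition \ref{prop:dense} show that $\nu$ is approximable.

Conversely, a cycle in $C(\calo)$ defines, by prolongation, a closed compactly supported current on $\calo$. Its class in $X$ therefore lies in the image of $p_*$, which is a closed subspace of $H_n(X;\rr)$.
\end{proof}

\subsection{Positive currents}

\begin{cor}
Let $(X,\omega)$ be a compact K\"ahler manifold of complex dimension $d$. Let $T$ be a closed strongly positive current of bidimension $(q,q)$, with $0<q<d$. For every $\eps>0$, the current $T$ is a weak limit of closed branched submanifolds of real dimension $2q$, with rational weights, all of whose tangent planes are within $\eps$ of complex planes with their complex orientation.
\end{cor}

\begin{proof}
Let $K\subset J^1$ be the bundle of complex $q$-planes, and let $\calo$ be its fiberwise $\eps$-neighborhood. The fibers of $\calo$ are connected. By the Leray--Hirsch theorem, $H_*(K;\rr)\to H_*(X;\rr)$ is onto, so all structure cycles are liftable. Let $\nu_0$ be the measure on $K$ obtained from the volume of $X$ and the unitarily invariant probability measures on the fibers. Its current is a constant multiple of $\omega^{d-q}$, hence is closed.

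Finally, strong positivity means that $T(a)\geq0$ whenever $\widehat a\geq0$ on $K$. Since $\widehat{\omega^q}>0$ on $K$, the extension theorem gives a measure $\nu$ on $K$ with $T=T_\nu$. Theorem \ref{thm:cone} applies.
\end{proof}

\subsection{Multivalued immersions}

By a {\em $Q$-valued map} $M\to Y$ we mean an open cover of $M$, with $Q$ smooth maps to $Y$ on each member, such that on overlaps the unordered $Q$-tuples of germs agree at every point. We call it an orientation preserving immersion if all its branches are.

\begin{cor}\label{cor:imm}
A closed connected oriented manifold $M$ of dimension $n\geq2$ has, for some $Q\geq1$, a $Q$-valued orientation preserving immersion into $T^n$ if and only if its real Euler and Pontryagin classes vanish. In that case, for any metric on $M$ and any flat metric on $T^n$, the differentials of all the branches can be taken arbitrarily close to isometries.
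\end{cor}

\begin{proof}
The differentials of such an immersion define a closed compactly supported current on the oriented frame bundle, which projects to $Q[M]$. Hence $H^n(M;\rr)$ injects into the cohomology of the frame bundle. By Poincar\'e duality, so does all of $H^*(M;\rr)$. Since $TM$ pulls back to a trivial bundle, its real characteristic classes vanish.

Conversely, assume that they vanish. Then the primitive generators of $H^*(SO(n);\rr)$ transgress to zero. So they extend to the oriented orthonormal frame bundle $P$, and $H_*(P;\rr)\to H_*(M;\rr)$ is onto by the Leray--Hirsch theorem.

Let $X=M\times T^n$. The graphs of the orientation preserving isometries $T_xM\to\rr^n$ form a subbundle $K\cong P\times T^n$ of $J^1$. Let $\calo$ be a thin fiberwise neighborhood of $K$. All structure cycles of $\calo$ are liftable. Let $\nu_0$ be the measure on $K$ obtained from the volume of $X$ and the Haar measure of $SO(n)$. The group $SO(n)$ has no nonzero invariant vector in $\wedge^k\rr^n$ for $0<k<n$. Hence $T_{\nu_0}$ is a combination of the averages of the closed submanifolds $M\times\{y\}$ and $\{x\}\times T^n$, and it is closed.

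Theorem \ref{thm:cone} now gives a closed branched submanifold directed by $\calo$, which we may take with integer weights. Its sheets are local graphs over $M$, and its total weight over a point of $M$ is a constant $Q$. It is the required map.
\end{proof}

\begin{numrmk}\label{rmk:sharp}
Branching cannot be avoided in Theorem \ref{thm:cone}. For $M=S^3$, an honest closed submanifold directed by $\calo$ would cover both $S^3$ and $T^3$. Nor can liftability be dropped. For $M=S^2$, the measure $\nu_0$ is still a structure cycle spread over all of $X$, but by Corollary \ref{cor:imm} no closed branched submanifold is directed by $\calo$.
\end{numrmk}

\subsection{Gaussian images}

We finish with a boundary value problem. Let $\xi_0$ be the oriented plane $\rr^n\times0\subset\rr^{n+m}$, and let $I\subset\xi_0$ be the open unit cube. Let $\cala$ be a connected open set of oriented $n$-planes containing $\xi_0$. We take $X=I\times\rr^m$ and $\calo=X\times\cala$.

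For $t\in\rr$ and $c\in C(\calo)$, we write $tI+c\geq0$ if $t\geq0$ and $(I,t\rho)+c\geq0$ for some compactly supported $\rho$ with $0\leq\rho\leq1$. An {\em $\cala$-filling} is a sum $I+z\geq0$, where $z\in C(\calo)$ is a cycle. It is a branched submanifold which agrees with the flat cube near the boundary, and all of whose tangent planes lie in $\cala$. Its {\em Gaussian image} is the measure
\[
g\mapsto\langle I+z,g\rangle=g(\xi_0)+\langle z,g\rangle
\]
on $\cala$. By Stokes' formula, the integral of the $n$-vector $\xi$ against this measure is $\xi_0$.

\begin{them}\label{thm:gauss}
Let $\lambda$ be a finite measure with compact support in $\cala$, such that $\int\xi\,d\lambda=\xi_0$. Then $\lambda$ can be approximated, on any finite set of continuous functions on $\cala$, by Gaussian images of $\cala$-fillings with rational weights.
\end{them}

\begin{proof}
The weights can be made rational as in Proposition \ref{prop:rational}, so we allow real weights. The fillings then form a convex set. If the theorem fails, there is a continuous function $g$ on $\cala$ whose integral against $\lambda$ is less than the infimum of its integrals over fillings. The function $\widehat{dx}$ has integral $1$ against $\lambda$ and over every filling. After subtracting a multiple of it, we may assume that $\int g\,d\lambda<0$, and that $\langle I+z,g\rangle\geq0$ for all fillings.

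Let $U$ be the union of the sets $D((I,\rho))$, for $\rho\geq0$. By Lemma \ref{lem:D}, it is open, it contains $I\times\cala$, and each of its fibers is $\cala$ or empty. Let $Z$ be the span of $I$ and the cycles in $C(\calo)$. Every element of $Z+C(U)$ lies below an element of $Z$. The functional $\langle\cdot,g\rangle$ is positive on $Z$. For $tI+z\geq0$ with $t>0$ this is our assumption. For $z\geq0$, it holds because $I+sz$ is a filling for every $s>0$.

Let $V$ be a positive extension to $Z+C(U)$, and put $\Lambda=\langle\cdot,g\rangle-V$ on $C(U)$. Let $e=(I,\rho)$ with $0\leq\rho\leq1$, and set $\tau=\int\rho\,dx$. Since $V(e)\leq V(I)=g(\xi_0)$, we have
\[
\Lambda(e)\geq(\tau-1)\,g(\xi_0).
\]
Apply Lemma \ref{lem:descent} to $K=\supp\rho\times(\supp\lambda\cup\{\xi_0\})$, and then Proposition \ref{prop:reg}. We get an $n$-form $a$ with $\widehat a\leq g+\eps$ on $K$, such that
\[
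\Lambda(e)-\eps\leq\int\rho(x)\,a_x(\xi_0)\,dx=\iint\rho(x)\,a_x(\xi)\,d\lambda(\xi)\,dx\leq\tau\int(g+\eps)\,d\lambda .
\]
Letting $\eps\to0$ and $\tau\to1$, we obtain $\int g\,d\lambda\geq0$, a contradiction.
\end{proof}

In particular, the converse of \cite{DLY} extends to integrands which are defined only on an open set of matrices. An example is the set $\{\det>0\}$ of nonlinear elasticity.

\begin{cor}
Let $W$ be a continuous function on a connected open set $\cala$ of $m\times n$ matrices, and let $A\in\cala$. Assume that
\[
\int_I\sum_{i=1}^QW(Du_i)\,dx\geq Q\,W(A)
\]
for every $Q$, and for every $Q$-valued map $u:I\to\rr^m$ whose branches have derivatives in $\cala$ and are all equal to $Ax$ near $\partial I$. Then $W$ is polyconvex at $A$. That is,
\[
W(A)\leq\sum_lt_lW(A_l)
\]
whenever $A_l\in\cala$, $t_l\geq0$, $\sum t_l=1$, and $\sum t_l\,M(A_l)=M(A)$ for every minor $M$.
\end{cor}

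\begin{proof}
After the shear $(x,y)\mapsto(x,y-Ax)$, we may assume that $A=0$. Identify a matrix $P$ with its graph. Let $\Xi(P)$ be the $n$-vector of this graph which projects to $\xi_0$. Up to signs, its components are $1$ and the minors of $P$. Apply Theorem \ref{thm:gauss} to $\lambda=\sum t_l|\Xi(A_l)|\,\delta_{A_l}$ and to the function $W/|\Xi|$. The total weight of a filling over a point of $I$ is locally constant, hence equal to $1$. So a filling whose weights have common denominator $Q$ is $1/Q$ times the graph of a $Q$-valued map as in the statement. The inequality follows in the limit.
\end{proof}

\end{document}
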